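# Pattern matching with errors via Lempel-Ziv compression: below $O(Nk)$, and deterministic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lempel-Ziv compression is usually something that a pattern matching algorithm has to cope with. We show that it can also speed up the search in an uncompressed text. Given a pattern $P[1..m]$, a text $T[1..N]$ and a threshold $k$, where do the fragments of $T$ within edit distance $k$ of $P$ end? Landau and Vishkin answered this in $O(Nk)$ time in 1989. Later improvements, up to the recent $\tilde O(N+k^3N/m)$ bound of Kociumaka, are faster only for $k<\sqrt m$. Using balanced grammars and unit-Monge matrices, we give a deterministic algorithm running in $\tilde O(Nk\,(k/m)^{1/100})$ time for all $\sqrt m\le k\le m$. Hence the Landau–Vishkin bound can be improved by a polynomial factor for $k=m^\kappa$ with any $0<\kappa<1$. For $\kappa=1$ this is impossible under the Strong Exponential Time Hypothesis. At $k=\sqrt m$ our running time is $\tilde O(k^{2.99}N/m)$, so the bound $k^3N/m$ conjectured by Cole and Hariharan is not the final answer.

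## 1 Introduction

A repetitive text can be stored in little space, and one would hope that it can be searched in little time, too. For exact occurrences this is known. If a text of length $N$ has a Lempel-Ziv (LZ) parse of size $n$, a pattern of length $m$ can be found in randomized $O(n\log^2\frac Nn+m)$ time, as shown by Farach and Thorup [7]. Gawrychowski [9] obtained deterministic $O(n\log\frac Nn+m)$ time by converting the parse into a balanced grammar, and for a text given as a grammar linear time is possible [8]. The searches one wants to run on repetitive data, however, usually allow errors. In this paper we consider *pattern matching with $k$ errors*: find the ends of all fragments of the text that can be turned into the pattern by at most $k$ insertions, deletions and substitutions. Here the complexity is open even for uncompressed strings. Can compression help even when the input is not compressed at all?

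The problem has a long history. Sellers [16] solved it in $O(Nm)$ time, and Landau and Vishkin [13] in $O(Nk)$. For small $k$ this was improved by Sahinalp and Vishkin [15], and then by Cole and Hariharan [6], who achieved $O(N+k^4N/m)$ and conjectured that the right exponent is 3. Charalampopoulos, Kociumaka and Wellnitz extended that bound to compressed strings [2] and lowered the exponent to 3.5 [3]. Very recently Kociumaka [11] reached $\tilde O(N+k^3N/m)$. None of these bounds is below $Nk$ once $k\ge\sqrt m$, and to our knowledge no polynomial improvement was known anywhere in that range. The known conditional lower bound is only $k^{2-o(1)}N/m$ [1, 3].

We show that the problem can be solved deterministically in $\tilde O(Nk\,(k/m)^{1/100})$ time for every $k\ge\sqrt m$. The hard instances turn out to have LZ parses of size not much larger than $k$. This alone does not help: Tiskin's algorithm for compressed texts [17] takes $\tilde O(nm)$ time, which for $n\approx k$ and $N\approx m$ is again the Landau–Vishkin bound. Our main technical result is an algorithm for LZ-compressed strings that beats both.

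Several of our tools are borrowed. Cutting the dynamic programming table into tiles along a grammar is due to Hermelin et al. [10]. The representation of tiles by permutations is due to Tiskin [17, 18], and the view of the table as a comparator network comes from Krusche and Tiskin [12]. Storing only the turning points of a boundary is known from run-length edit distance [5]. Voting with aperiodic fragments appears in [2, 6], and reusing distance matrices between neighbouring positions of a periodic text appears in [3]. What is new is a bound on the number of turning points in an arbitrary table, and a way of removing them where that bound fails.

## 2 Overview of the algorithm

We may assume that $N=O(m)$. The goal is then $\tilde O(mk/y)$ time, where $y\approx(m/k)^{1/100}$.

We first look for $2k$ disjoint fragments of the pattern that are rare in the text. If they exist, few positions need to be verified. Otherwise both the pattern and the relevant part of the text have LZ parses of size $\tilde O(ky)$. Balanced grammars then cut the table into *tiles* of side about $m/(ky^3)$. There are few distinct tiles, so we can preprocess them all.

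The boundaries of the tiles are still too long to be written down. We store only their local minima, which we call *corners*, and cross a tile in time nearly proportional to the number of corners. The key observation is that corners can be crowded for only two reasons. Either the values in the table grow quickly, which cannot happen often because we only care about values up to $k$, or the two strings nearly match along a nearby diagonal.

Many diagonals can nearly match only where both strings have very short periods. There the table looks the same along many narrow bands of diagonals, so a single distance matrix serves all of them. Moreover, an optimal path that starts among crowded corners cannot leave its band. We handle such corners with the shared matrix and delete them before crossing the tiles. This is done separately in every *box*, a square of side about $my/k$.

## 3 Preliminaries

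We work in the word RAM, with letters that can be compared in constant time. The notation $\tilde O$ hides factors polylogarithmic in $m$. Let $\operatorname{ed}$ denote the edit distance. The *answer* at position $j$ is
$$\min\{k+1,\ \min_{i\le j}\operatorname{ed}(P,T[i+1..j])\},$$
and we compute the answers at all positions. An *occurrence* is a fragment within distance $k$ of $P$. Its length is between $m-k$ and $m+k$, so we assume $N\ge m-k$.

A positive integer $q$ is a *period* of $S$ if $S[i]=S[i+q]$ whenever both sides are defined. By the periodicity lemma, if the smallest period of $S$ is $q\le p$, then every fragment of $S$ of length at least $2p$ also has smallest period $q$.

An *LZ parse* splits a string into phrases, each consisting of a possibly empty copy of a fragment starting earlier, followed by one letter. The greedy parse is the smallest and can be computed in near-linear time. A *balanced grammar* derives exactly one string using rules $A\to a$ and $A\to BB'$, where each of $B,B'$ derives at least a quarter of the letters derived by $A$.

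We use four known results.

**Lemma 1 ([13]).** Strings of length $O(m)$ can be preprocessed in $\tilde O(m)$ time so that the longest common prefix of any two suffixes can be found in constant time, and the answers at any $k$ consecutive positions in $O(k^2)$ time.

**Lemma 2 ([14]).** If a string of length $M\ge2$ has at most $\delta\ell$ distinct substrings of each length $\ell$, then its greedy LZ parse has size $O(\delta\log M)$.

**Lemma 3 ([4], see [9, Section 5]).** An LZ parse of size $n$ of a string of length $M\ge 2$ can be converted into a balanced grammar in $O(n\log M)$ time.

For a permutation $\pi$ of the $M$ unit segments of an integer interval, let $K_\pi(u,d)$ be the number of segments to the left of $u$ that $\pi$ maps to the right of $d$.

**Lemma 4 ([18]).** Given $\pi_1$ and $\pi_2$, we can compute in $O(M\log M)$ time a permutation $\pi$ with $K_\pi(u,d)=\min_e\,(K_{\pi_1}(u,e)+K_{\pi_2}(e,d))$ for all $u,d$.

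From now on $\sqrt m\le k\le m$. We set
$$r=\lfloor m/k\rfloor,\qquad y=\lfloor r^{1/100}\rfloor,\qquad x=\lfloor r/y^3\rfloor,\qquad L=xy^4,$$
$$c=y^6,\qquad \lambda=y^{10},\qquad p=y^{14},\qquad w=y^{32},\qquad \Theta=y^{43},\qquad C=5p.$$
If $y=1$ then $m/k=O(1)$ and the Landau–Vishkin algorithm already meets our bounds, so we assume $y\ge2$. We will use that $k\le m/8$ and
$$x\ge y^{97},\qquad \frac{ry}2\le L\le \min\{ky,m\},\qquad \frac{cL}{\lambda}=\frac{\lambda L}{p}=\frac{p^2L}{w}=x. \tag{1}$$

## 4 Profiles toolbox

It is convenient to allow only insertions and deletions; substitutions will be restored in Theorem 1. For strings $X[1..a]$ and $Y[1..b]$, the usual table satisfies
$$H(i,j)=\begin{cases}H(i-1,j-1)&\text{if }X[i]=Y[j],\\ 1+\min\{H(i-1,j),H(i,j-1)\}&\text{otherwise.}\end{cases}$$
The *cell* $(i,j)$, for $1\le i\le a$ and $1\le j\le b$, lies on the *diagonal* $j-i$. It is a *mismatch* if $X[i]\ne Y[j]$. The table can be evaluated in place, keeping one number per diagonal.

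**Definition 1.** Let $I\subseteq[-a,b]$ be an interval of at least two diagonals. A *profile* on $I$ is an integer function $f$ with $|f(d+1)-f(d)|=1$. A *corner* is a local minimum of $f$ other than an endpoint of $I$. A *run* on $I$ goes through the cells on the diagonals of $I$, with $(i,j)$ preceding $(i',j')$ whenever $i\le i'$ and $j\le j'$. At a mismatch on diagonal $d$, it replaces $f(d)$ by one plus the smallest value at a neighbour of $d$ in $I$.

Each cell either changes nothing or raises a local minimum by 2, so we always hold a profile. Cells on equal or adjacent diagonals come in a fixed order, and all other cells commute. Hence the final profile $f^*$ does not depend on the order. We go row by row unless stated otherwise. The *rise* of a diagonal $d$ is $f^*(d)-f(d)$.

When $I$ is not mentioned, it is the whole range $[-a,b]$. Its endpoints contain no cells, so their values never change. A profile is determined by its values at the corners and the endpoints, and we call this list its *description*.

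A *walk* on $I$ is the trajectory of a token during a run. Before and after each cell, the token may make any number of moves to neighbouring diagonals of $I$, at cost 1 each. It must not be on the diagonal of a mismatch while that mismatch is processed. Let $D_I(u,d)$ be the smallest cost of a walk from $u$ to $d$, and write $D$ for the whole range. Clearly $D\le D_I$.

**Lemma 5.** We have $f^*(d)=\min_u\,(f(u)+D_I(u,d))$, and the minimum is attained at a corner or an endpoint. For $u<u'$, the difference $D_I(u',d)-D_I(u,d)$ is nonincreasing in $d$.

*Proof.* The formula follows by induction on the number of cells. After a mismatch on $d$, the token can reach $d$ only from a neighbour, and no other value is affected. Any walk can be extended backwards by descending along $f$ to a corner or an endpoint, without changing its total value.

For the last claim let $d<d'$. Walks from $u$ to $d'$ and from $u'$ to $d$ must meet if we interleave their moves one at a time. Exchanging their remaining parts gives $D_I(u,d)+D_I(u',d')\le D_I(u,d')+D_I(u',d)$. ∎

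In particular, $D_I(u,\cdot)$ is the result of a run on the *cone* $d\mapsto|d-u|$. We call a walk *optimal* if it attains the minimum in Lemma 5.

We need two ways of executing a run. The first pays for the rise, as in [13]. The second pays only for the corners.

**Lemma 6.** Given constant time longest common prefix queries, a run can be simulated with $\tilde O(|I|)$ initial work and $\tilde O(1)$ work for each cell that changes the profile.

*Proof.* For every current local minimum, including those at the endpoints, keep the next mismatch on its diagonal in a priority queue. A local minimum remains one until it is raised, and raising it creates at most two new ones. Each new entry is found with one query. ∎

**Lemma 7.** Suppose that entries of $D_I$ are available in $\tilde O(1)$ time. Then the description of $f^*$ can be computed from that of $f$ in $\tilde O(1+s+s^*)$ time, where $s$ and $s^*$ are their numbers of corners.

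*Proof.* By Lemma 5, $f^*$ is the lower envelope of $s+2$ functions $f(u)+D_I(u,\cdot)$. A function with larger $u$ beats one with smaller $u$ on a suffix of $I$, which can be found by binary search. Inserting the functions from left to right into a stack therefore yields the envelope in $\tilde O(1+s)$ time. Any value $f^*(d)$ is then available in $\tilde O(1)$ time.

The profile $f^*$ is monotone on $[d,d']$ exactly when $|f^*(d')-f^*(d)|=d'-d$. We start with $I$ and keep halving the intervals on which $f^*$ is not monotone. Each of them contains one of the $O(1+s^*)$ turning points, so $\tilde O(1+s^*)$ intervals are visited. ∎

The next lemma explains why there are usually few corners. Call a diagonal $d$ *cheap* if $D(u,d)\le2\lambda$ for some $u$. This property depends only on $X$ and $Y$. If a profile has corners $d_1<d_2<\cdots$, call $d_i$ *crowded* when $d_{i-c}$ and $d_{i+c}$ exist and $d_{i+c}-d_{i-c}\le\lambda$.

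**Lemma 8.** Let $g$ be a profile with $f\le g\le f^*$. All but $O(c+c(a+b)/\lambda)$ corners of $g$ are crowded. If a corner $d_i$ is crowded, then it is cheap, or one of $d_{i-c},d_i,d_{i+c}$ has rise at least $c$.

*Proof.* The differences $d_{i+c}-d_{i-c}$ sum to at most $2c(a+b)$, which gives the first claim.

Let $d=d_i$ and $e\in\{d_{i-c},d_{i+c}\}$. On the way from $e$ to $d$ we step down into each of $c$ corners, so
$$g(d)\le g(e)+|d-e|-2c. \tag{2}$$
Take an optimal walk to $d$, and let $u$ be its start. If it visits $e$, then
$$f^*(d)\ge f(u)+|u-e|+|e-d|\ge f(e)+|e-d|.$$
Together with (2), this gives $(f^*(d)-g(d))+(g(e)-f(e))\ge2c$. Hence $d$ or $e$ has rise at least $c$.

If the walk visits neither choice of $e$, then $|u-d|\le\lambda$. Its cost is $f^*(d)-f(u)\le f^*(d)-f(d)+\lambda$. So either $d$ has rise at least $c$, or the cost is at most $2\lambda$. ∎

## 5 Constructing balanced grammars

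We first show that only compressible instances can be hard.

**Lemma 9.** Let $|T|\le3m/2$. In $\tilde O(mk/y)$ time we can either compute all answers, or find a fragment $T'$ of $T$ that contains all occurrences, such that both $P$ and $T'$ have LZ parses of size $\tilde O(ky)$.

*Proof.* Let $R=r/y$. A string is *rare* if it appears at most $R$ times in $T$, and *frequent* otherwise. Using the suffix tree of $T$, repeatedly cut off the shortest rare prefix of what remains of $P$. Stop when $2k$ prefixes have been cut off, or when no rare prefix exists.

Suppose that we obtain $2k$ rare fragments. Whenever a fragment ending at position $i$ of $P$ appears in $T$ ending at position $j$, cast a vote for $j+m-i$. There are at most $2kR$ votes. An alignment with at most $k$ errors leaves at least $k$ of the fragments intact. Hence the end of every occurrence has at least $k$ votes within distance $k$.

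Split the positions into intervals of length $k$. At most $6R$ intervals receive at least $k$ votes together with their two neighbours. We apply Lemma 1 to these, in $O(Rk^2)=O(mk/y)$ total time. All other answers are $k+1$.

Otherwise $P$ consists of frequent (or empty) strings separated by fewer than $2k$ letters. A substring of a frequent string is frequent, and there are at most $|T|/R=O(ky)$ frequent strings of any one length. So $P$ has $O(ky+k\ell)$ distinct substrings of length $\ell$, and Lemma 2 applies.

It remains to choose $T'$. Every occurrence has length at least $7m/8$, so it crosses the middle of $T$. It is a concatenation of at most $2k+1$ strings, each a substring of $P$ or a single letter, and the same holds for its parts on the two sides of the middle. Starting from the middle, greedily take up to $2k+1$ longest such strings to the right, and as many to the left. The family of allowed strings is closed under taking substrings, so the greedy choice reaches at least as far as any other. The resulting fragment $T'$ therefore contains all occurrences. Only $O(k\ell)$ of its distinct substrings of length $\ell$ do not appear in $P$, so Lemma 2 applies again. ∎

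Small parses let us preprocess all tiles, as in [10, 17].

**Lemma 10.** Consider two strings of length $O(m)$, both longer than $x$, with LZ parses of size $n$. In $\tilde O(m+n^2x)$ time we can split both into *blocks* of lengths in $(x/4,x]$ so that, for any block $X$ of the first and any block $Y$ of the second, entries of $D$ are available in $\tilde O(1)$ time.

*Proof.* Build balanced grammars using Lemma 3. The blocks are the maximal subtrees of the derivation trees with at most $x$ leaves. By balance, each has more than $x/4$ leaves.

For strings $X,Y$, label the unit segments of $[-a,b]$ increasingly from left to right. At each mismatch on diagonal $d$, swap the two labels adjacent to $d$ if the left one is smaller. Let $\pi$ be the resulting permutation. In a run on the cone at $u$, the descending segments are at all times exactly those whose labels started to the left of $u$. The value at $b$ stays $b-u$, so
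$$D(u,d)=d-u+2K_\pi(u,d).$$

If $X$ or $Y$ is split into two parts, the run splits into two consecutive runs. Then $D$ is the min-plus product of their matrices, once both permutations are shifted to their places and padded with fixed points. The terms $d-u$ telescope, so Lemma 4 computes $\pi$ from the permutations of the two parts.

We do this bottom-up for all $\tilde O(n^2)$ pairs of nonterminals deriving at most $x$ letters each, in $\tilde O(x)$ time per pair. A range tree over each permutation returns $K_\pi(u,d)$ in $\tilde O(1)$ time. ∎

## 6 Processing balanced grammars

Greedily group consecutive blocks into *chunks* of length at most $L$. Each chunk consists of $O(y^4)$ blocks, and all chunks except the last one of each string are longer than $L-x$. A pair of blocks is a *tile*, and a pair of chunks is a *box*.

There are $O(m^2/L^2)$ boxes and $m^2/L=O(mk/y)$, so we can afford $\tilde O(L)$ time per box. We start with a procedure that may be slower than this by a factor of $y^4$, and then remove that factor.

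**Lemma 11.** For a box and a profile $f$, we can compute $f^*$ in $\tilde O(L+y^4s)$ time, where $s$ is the largest number of corners of a profile $g$ with $f\le g\le f^*$ that the procedure encounters.

*Proof.* Number the blocks of both chunks. In round $t$, process all tiles whose two indices sum to $t$. There are $O(y^4)$ rounds with $O(y^4)$ tiles each. The ranges of diagonals of the tiles in one round share only endpoints.

Between rounds we store the description of the current profile. In each round we cut it into these ranges, apply Lemma 7 to each tile, and glue the results. A round takes $\tilde O(y^4+s)$ time, and $y^8\le L$. ∎

Now fix a box formed by chunks $X[1..a]$ and $Y[1..b]$ with $a,b\in(L-x,L]$. Lemma 8 leaves the cheap diagonals uncontrolled, so we need to understand where they are.

A diagonal $d$ is *upper* if $d\ge\max\{0,b-a\}$, and *lower* if $d\le\min\{0,b-a\}$. Fewer than $x$ diagonals are neither. Exchanging $X$ and $Y$ turns lower diagonals into upper ones. We therefore describe everything for the upper diagonals and apply it to both kinds. An upper diagonal $d$ has $b-d$ cells, and compares a prefix of $X$ with a suffix of $Y$.

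Split $X$ from the left into *pieces*, each time taking the longest prefix that has a period at most $p$. Split $Y$ from the right in the same way. With the Knuth–Morris–Pratt algorithm this takes $O(L)$ time. Let $X_0$ consist of the first $8\lambda$ pieces of $X$, and $Y_0$ of the last $8\lambda$ pieces of $Y$; if there are fewer pieces, take the whole chunk. An upper diagonal is *short* if it has at most $\ell_0=\min\{|X_0|,|Y_0|\}$ cells, and *long* otherwise.

**Lemma 12.** Only $O(x)$ long diagonals are cheap.

*Proof.* If long diagonals exist, then $\ell_0<\min\{a,b\}$, so the shorter of $X_0,Y_0$ has exactly $8\lambda$ pieces. Assume that it is $X_0$. The other case is symmetric, with the run going column by column.

Extend every odd-numbered piece of $X_0$ by the next letter. This gives $4\lambda$ disjoint fragments, none of which has a period at most $p$. Two appearances of such a fragment in $Y$ start more than $p$ positions apart, so each fragment appears $O(L/p)$ times.

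Discard the $O(\lambda)$ long diagonals that are within distance $2\lambda$ of a diagonal that is not long. Let $d$ be any other cheap long diagonal. A walk of cost at most $2\lambda$ to $d$ stays on diagonals that have cells in all rows of $X_0$. For at least $2\lambda$ of the fragments, it makes no move while their rows are processed. Each of these fragments then appears in $Y$ on a diagonal within distance $2\lambda$ of $d$.

There are $O(\lambda L/p)$ appearances in total, and each serves at most $4\lambda+1$ diagonals $d$. Since each $d$ needs $2\lambda$ of them, there are $O(\lambda L/p)=O(x)$ such diagonals. ∎

The short diagonals can all be cheap, but they are very regular. A *row cut* is a boundary $i$ of a piece of $X_0$, including $0$ and $|X_0|$. A *column cut* is a boundary $j$ of a piece of $Y_0$, including $b-|Y_0|$ and $b$. The $O(\lambda^2)$ differences $j-i$ are called *critical*. They include both extreme short diagonals, $b-\ell_0$ and $b$.

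A *zone* is a maximal interval of short diagonals that are at distance more than $\Theta$ from every critical one. There are $O(\lambda^2)$ zones. The first cells of all diagonals of a zone $G$ lie in the same piece of $Y$. Let $q_G\le p$ be the smallest period of that piece.

**Lemma 13.** Let $G$ be a zone on which there is a walk of cost at most $C$, and let $q=q_G$. If an interval $J$ has more than $q$ diagonals, and both $J$ and $J+q$ are contained in $G$, then
$$D_{J+q}(u+q,d+q)=D_J(u,d)\qquad\text{for all }u,d\in J.$$

*Proof.* A diagonal $d$ meets the row cut $i$ after $i$ cells, and the column cut $j$ after $j-d$ cells. For $d\in G$ these numbers differ by more than $\Theta$. So all diagonals of $G$ meet the same cuts in the same order, starting with the row cut $0$ and ending with the column cut $b$. Split this sequence into maximal *groups* of cuts of one kind.

For an interval $[d_1,d_2]\subseteq G$, assign rows to the groups as follows:

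- a group of row cuts from $i$ to $i'$ gets the rows $(i,i']$;
- a group of column cuts from $j$ to $j'$ gets the rows $(j-d_2,\,j'-d_1]$.

The rows between two consecutive groups form a *gap*. Every gap has more than $\Theta$ rows, and all its cells compare one fixed piece of $X$ with one fixed piece of $Y$. The two gaps around a group of row cuts share their piece of $Y$, which also covers the group itself. The same holds for a group of column cuts and a piece of $X$. The first and the last group are likewise covered by a piece of their single adjacent gap.

Take first the interval $G$ itself. In every gap, the given walk spends at least $(\Theta-C)/(C+1)\ge2p$ consecutive rows without moving. So the two pieces of the gap have a common substring of length $2p$. They therefore have the same smallest period, and are fragments of the same periodic word. Consecutive gaps share a piece, so this period is $q$ in all gaps.

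Now compare the runs on $J$ and $J+q$, measuring diagonals from the left end of the interval. A group of row cuts keeps its rows, while its columns move by $q$ inside a piece with period $q$. A group of column cuts keeps its columns, while its rows move by $q$ inside a piece with period $q$. In both cases the sequence of mismatches is unchanged. For the same reason, the rows of a gap form the same $q$-periodic sequence in both runs, except that one run has $q$ more of them.

It remains to check that these additional rows have no effect. In a gap, every $q$-th diagonal has no mismatches, so its value stays constant. The interval contains at least one such diagonal. These diagonals split it into independent parts of fewer than $q$ diagonals each.

Every value in a part stays within $q$ of an adjacent constant value, so it is raised at most $q$ times. Hence a part changes fewer than $q^2$ times. If $q$ consecutive rows leave a part unchanged, then by periodicity so do all later rows of the gap. So nothing changes after the first $q^3<\Theta$ rows.

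The two runs thus act identically on all profiles, and in particular on cones. ∎

We can now cover almost all cheap diagonals by narrow intervals with known matrices.

**Lemma 14.** In $\tilde O(L)$ time we can find disjoint intervals, called *bands*, each with between $w$ and $2w$ diagonals, such that:

1. for every band $I$, entries of $D_I$ are available in constant time, and $D_I(d,d)\le C$ for all $d\in I$;
2. only $O(x)$ diagonals outside the bands are cheap or within distance $\lambda$ of a band.

*Proof.* Consider a zone $G$ with at least $2w$ diagonals, and let $q=q_G$. Let $I$ consist of its first $q\lceil w/q\rceil$ diagonals. For each $u\in I$, simulate the run on $I$ from the cone at $u$ using Lemma 6, and abort as soon as some value has grown by more than $C$. Over all zones, this takes $\tilde O(\lambda^2w^2C)=\tilde O(y^{98})$ time, which is $\tilde O(L)$.

If no run is aborted, we have the whole table $D_I$, and $D_I(d,d)\le C$ for all $d\in I$. By Lemma 13, all translates of $I$ by multiples of $q$ inside $G$ have the same table. We cut $G$ from the left into such translates, and declare them bands. Fewer than $2w$ diagonals are left over. This gives (1).

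We claim that no run is aborted if $G$ contains a cheap diagonal at distance more than $2\lambda$ from both its ends. Indeed, the corresponding walk has cost at most $2\lambda$ and lies in an interval $J\subseteq G$ of $2\lambda+p+1$ diagonals. By Lemma 13, every translate of $J$ by a multiple of $q$ inside $G$ also carries a walk of cost at most $2\lambda$.

Each $d\in I$ is within distance $q$ of such a translate contained in $I$. Moving to the start of that walk, following it, and moving back shows that
$$D_I(d,d)\le2(q+|J|)+2\lambda\le4p+6\lambda+2\le C.$$
Thus $D_I(u,d)\le|u-d|+C$ for all $u\in I$, which proves the claim.

Consequently, the diagonals counted in (2) are among the following:

- the fewer than $x$ diagonals that are neither upper nor lower;
- the $O(x)$ cheap long diagonals from Lemma 12;
- the $O(\lambda^2\Theta)$ short diagonals outside the zones;
- $O(w)$ further diagonals per zone.

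The last two kinds contribute $O(y^{63})=O(x)$. ∎

**Lemma 15.** For a box with both sides in $(L-x,L]$ and a profile $f$, we can compute $f^*$ in $\tilde O(L+\rho/y^2)$ time, where $\rho$ is the sum of the rises of all diagonals.

*Proof.* Construct the bands using Lemma 14. By its property (1), a diagonal in a band has rise at most $C$ for every initial profile. Call a corner $u$ of $f$ *trapped* if it lies in a band that contains at least $C$ corners of $f$ on each side of $u$.

An optimal walk that starts at a trapped corner $u$ stays in its band. To see this, let $e$ be the $C$-th corner to the left or to the right of $u$. As in (2), we have $f(u)+|u-e|\ge f(e)+2C$. On the other hand, the value at $e$ never exceeds $f(e)+C$ during the run. If the walk reached $e$, its initial part could be replaced by a better one.

The algorithm has three steps.

1. For every band $I$, compute $\min_{u\in I}(f(u)+D_I(u,d))$ for all $d\in I$. By Lemma 7 this takes $\tilde O(L)$ time in total.
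2. Let $h(d)=\min_u\,(f(u)+|d-u|)$, where $u$ ranges over the two endpoints and the corners of $f$ that are not trapped. This is a profile with $h\ge f$, and all its corners are among these $u$. Compute $h^*$ using Lemma 11.
3. Return the pointwise minimum of the results.

Both computations give upper bounds on $f^*$. By Lemma 5, every value of $f^*$ is attained by a walk that starts at a corner or an endpoint. If the start is trapped, the walk is accounted for in step 1, and otherwise in step 2. So the result is $f^*$.

Moreover, if $d$ is outside the bands, then $h^*(d)=f^*(d)$. Hence the rise of such a diagonal for $h$ is at most its rise for $f$.

To bound the time of step 2, we count the corners of an arbitrary profile $g$ with $h\le g\le h^*$.

*Inside the bands.* At most $2C$ corners of $f$ in a band are not trapped. So the band splits into $O(C)$ intervals on which $h$ is monotone. On such an interval $g-h$ is monotone too, and it takes values in $[0,C]$. It changes by 2 whenever $g$ steps against the direction of $h$, so $g$ has $O(C)$ corners there. All bands together contain $O(C^2L/w)=O(x)$ corners.

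*Outside the bands.* By Lemma 14, only $O(x)$ corners are cheap or within distance $\lambda$ of a band. By Lemma 8 applied to $h$, only $O(c+cL/\lambda)=O(x)$ corners are not crowded. For every remaining corner $d_i$, the diagonals $d_{i-c},d_i,d_{i+c}$ lie outside the bands, and one of them has rise at least $c$ for $h$. It then has rise at least $c$ for $f$ as well. There are at most $\rho/c$ such diagonals, and each is charged at most three times.

So $g$ has $O(x+\rho/c)$ corners. By Lemma 11, step 2 takes $\tilde O(L+y^4x+y^4\rho/c)=\tilde O(L+\rho/y^2)$ time. ∎

**Theorem 1.** Let $\sqrt m\le k\le m$, $r=\lfloor m/k\rfloor$ and $y=\lfloor r^{1/100}\rfloor$. Given LZ parses of size at most $n$ of a pattern $P[1..m]$ and of a text $T$ of length at most $2m$, pattern matching with $k$ errors can be solved deterministically in $\tilde O(mk/y+n^2r/y^3)$ time.

*Proof.* We can afford to decompress both strings. Insert a new letter \$ after every letter of both. This at most doubles the sizes of the parses. It is well known that it also turns the edit distance into exactly half of the distance with insertions and deletions only (see [17]).

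Let $H$ be the table of the new strings, with $H(i,0)=i$ and $H(0,j)=j\bmod 2$. Then
$$H(2m,2j)=2\min_{i\le j}\operatorname{ed}(P,T[i+1..j]).$$
The initial values form a profile, and the bottom row of $H$ is part of the result of the run. It suffices to compute this result with all values capped at $2k+1$.

Apply Lemma 10 in $\tilde O(m+n^2r/y^3)$ time, and go through the boxes row by row, storing the current profile explicitly. If all values in the range of a box exceed $2k$, skip it. Values never decrease, and the capped values after a cell depend only on the capped values before it. So skipping does not affect the capped result.

The $O(m/L)$ boxes that involve a last chunk are processed using Lemma 11 with the trivial bound $s=O(L)$. This takes $\tilde O(my^4)=\tilde O(mk/y)$ time in total. All other boxes are processed using Lemma 15.

If a box is not skipped, some value in its range is initially at most $2k$. The values at its endpoints are then at most $2k+2L$, and they do not change. So afterwards all values in its range are at most $2k+4L$.

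It follows that each of the $O(m)$ diagonals rises by $O(k+L)=O(ky)$ during the whole computation. The quantities $\rho$ from Lemma 15 therefore sum to $O(mky)$. By (1), the boxes take
$$\tilde O\!\left(\frac{m^2}{L^2}\cdot L+\frac{mky}{y^2}\right)=\tilde O(mk/y)$$
time in total. ∎

**Theorem 2.** Given a pattern $P[1..m]$, a text $T[1..N]$ and a threshold $\sqrt m\le k\le m$, pattern matching with $k$ errors can be solved deterministically in $\tilde O(Nk\,(k/m)^{1/100})$ time.

*Proof.* Cover $T$ by $O(N/m)$ windows of length at most $\lfloor3m/2\rfloor$, starting every $\lfloor m/4\rfloor$ positions. Every occurrence has length at most $9m/8$, so it lies inside some window. The answer at a position is thus the minimum of its answers in the windows containing it.

Apply Lemma 9 to each window. If it does not return the answers, apply Theorem 1 to $P$ and $T'$ with $n=\tilde O(ky)$. Since $n^2r/y^3=\tilde O(k^2r/y)=\tilde O(mk/y)$, each window takes $\tilde O(mk/y)$ time. The total is $\tilde O(Nk/y)$. ∎

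## 7 Conclusions

Let $k=m^\kappa$ for a constant $0<\kappa\le1$. The bound $O(Nk)$ is beaten by a polynomial factor for $\kappa<1/2$ by [11], and for $1/2\le\kappa<1$ by Theorem 2. For $\kappa=1$ such an improvement would refute the Strong Exponential Time Hypothesis [1]. Under that hypothesis, this determines exactly when the Landau–Vishkin algorithm can be improved polynomially.

Running our algorithm with threshold $\lceil\sqrt m\rceil$ also solves the problem for every smaller $k$, in $\tilde O(Nm^{0.495})$ time. This is below $k^3N/m$ already for $k\ge m^{0.499}$. For substantially smaller $k$ we do not improve on [11].

We made no attempt to optimize the exponent $1/100$. Most of the loss comes from the treatment of short periods in Lemma 14. A large gap to the lower bound $k^{2-o(1)}N/m$ remains, and closing it is the main open question.
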